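\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\N}{\mathcal N}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Qq}{\mathcal Q}
\newcommand{\bE}{\mathbf E}
\newcommand{\bX}{\mathbf X}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Schr\"odinger map flows near Bloch points]{On global dynamics of three dimensional Schr\"odinger map flows near Bloch points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Schr\"odinger map flow, Landau--Lifshitz equation, Bloch point, singular harmonic maps, stability}

\begin{document}

\begin{abstract}
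We prove that every harmonic map of the form $q(x/|x|)$ from $\R^3$ to $\Sp$, in particular the hedgehog $x/|x|$, is asymptotically stable under the Schr\"odinger map flow with the singular point held at the origin. The degree is arbitrary and no symmetry is assumed. Small localized perturbations, compatible at the origin, give global weak solutions which conserve energy and are classical away from the origin. They converge to the harmonic map uniformly on $\R^3$, and decompose in the energy space into the harmonic map and a linear spin wave. The same results hold for cones over unobstructed holomorphic spheres in any K\"ahler manifold.
\end{abstract}
\maketitle

\section{Introduction}

Let $(\N,J,g)$ be a K\"ahler manifold. We study maps $u:[0,\infty)\times\R^3\to\N$ which solve
\begin{align}\label{SL}
u_t=J(u)\tau(u),\qquad u(0)=u_0,
\end{align}
where $\tau$ is the tension field. For $\N=\Sp$ this is the undamped Landau--Lifshitz equation $u_t=u\times\Delta u$. A three dimensional ferromagnet has topological point defects, called Bloch points. They are modelled by the stationary weak solutions
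\begin{align*}
Q(x)=q(\omega),\qquad r=|x|,\quad \omega=x/|x|,
\end{align*}
where $q:\Sp\to\N$ is a smooth harmonic map. This paper concerns their nonlinear stability.

For regular data, the local theory of \eqref{SL} goes back to \cite{SSB,DW}, and small data in the critical space give global solutions for the target $\Sp$ \cite{BIKT}. The dynamics near smooth harmonic maps on $\R^2$ were studied under equivariance in \cite{GKT,GNT,BT,MRR}, where both stability and instability occur. On the hyperbolic plane, Lawrie--L\"uhrmann--Oh--Shahshahani \cite{LLOS} and Li \cite{Li} proved asymptotic stability of holomorphic maps under perturbations without symmetry. Ibrahim--Melcher--Shimizu \cite{IMS} recently treated Bloch walls. In all these works the stationary solution is smooth.

For point singularities there is a well developed static theory, see \cite{BCL,AS,HM,GL}. On the dynamical side, El\'ias et al.\ \cite{ECNV} computed the linear scattering of spin waves by a Bloch point. The nonlinear problem has coefficients of size $r^{-2}$, so the local theory quoted above does not apply. In the physics literature this divergence has motivated modifications of the equation \cite{Ku}. We know of no earlier nonlinear stability theorem for a singular solution of \eqref{SL}.

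We fix an isometric embedding of a neighborhood of $q(\Sp)$ into some $\R^N$, with second fundamental form $\mathrm{II}$. A weak solution is a map with values in this neighborhood and locally square integrable first derivatives, which satisfies $\Delta u-\mathrm{II}(\nabla u,\nabla u)=-J(u)u_t$ in distributions on $(0,\infty)\times\R^3$. We denote by $H$ the Jacobi operator of $Q$. It acts on sections of $Q^*T\N$, on which we write $i$ for $J$. Finally, we put
\[
\|f\|_{*}=\|f\|_{H^1(\R^3)}+\|f\|_{L^\infty}+\||x|\nabla f\|_{L^\infty}.
\]

\begin{Theorem}\label{T1}
Let $\N=\Sp$ and let $q:\Sp\to\Sp$ be any harmonic map. There are $\epsilon_0,\delta_0,C>0$ with the following property. Suppose that $0<\epsilon\le\epsilon_0$, that $u_0:\R^3\setminus\{0\}\to\N$ is smooth, and that for some harmonic map $q_0:\Sp\to\N$
\begin{equation}\label{data}
\begin{aligned}
\sum_{j+k\le 9}|(r\partial_r)^j\nabla_\omega^k(u_0-q_0)|&\le\epsilon r^8&&(r\le1),\\
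\sum_{j+k\le 9}|\partial_r^j\nabla_\omega^k(u_0-q)|&\le\epsilon r^{-2}&&(r\ge1).
\end{aligned}
\end{equation}
Then \eqref{SL} has a global weak solution with
\begin{align}\label{bound}
\sup_{t\ge0}\big(\|u(t)-Q\|_*+\|u_t(t)\|_*\big)\le C\epsilon .
\end{align}
It is the only weak solution for which the left side of \eqref{bound} is at most $\delta_0$. Moreover:
\begin{itemize}
\item $u$ is a classical solution for $x\ne0$, and it conserves the relative energy $\lim_{R\to\infty}\frac12\int_{|x|<R}(|\nabla u|^2-|\nabla Q|^2)dx$.
\item For every $t$, the maps $u(t,r\,\cdot)$ converge in $C^2(\Sp)$ to a harmonic map as $r\to0$.
\item We have
\begin{align}\label{conv}
\lim_{t\to\infty}\|u(t)-Q\|_{L^\infty(\R^3)}=0.
\end{align}
\item There is an $H^1$ section $h_+$ of $Q^*T\N$ such that
\begin{align}\label{scat}
\lim_{t\to\infty}\|u(t)-Q-e^{-itH}h_+\|_{H^1(\R^3;\R^N)}=0.
\end{align}
\end{itemize}
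\end{Theorem}

\begin{Remark}
The initial tangent map $q_0$ may differ from $q$, and the tangent map is free to evolve. By \eqref{conv} it returns to $q$. The factor $r^8$ in \eqref{data} is a compatibility condition, which keeps four time derivatives of the solution in $H^1$ at $t=0$.
\end{Remark}

\begin{Remark}
The smallness in \eqref{bound} keeps the singular point at the origin. We do not treat moving defects, and we do not claim uniqueness among all weak solutions. A fixed defect is the natural model for small perturbations in a crystal: Kim--Tchernyshyov \cite{KT} found that the lattice pins a Bloch point, with a maximal force independent of the lattice spacing.
\end{Remark}

\begin{Remark}
Brezis--Coron--Lieb \cite{BCL} showed that a nonconstant $Q$ is energy minimizing only when $q$ is an isometry. This is consistent with Theorem \ref{T1}, because competitors of lower energy have to move or split the singularity.
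\end{Remark}

Theorem \ref{T1} is a special case of a result for K\"ahler targets, which needs no curvature assumption.

\begin{Theorem}\label{T2}
Let $\N$ be a K\"ahler manifold, and let $q:\Sp\to\N$ be a holomorphic map whose Dolbeault cohomology group $H^{0,1}(\Sp,q^*T\N)$ vanishes. Then Theorem \ref{T1} holds with ``harmonic'' replaced by ``holomorphic''.
\end{Theorem}

Indeed, a harmonic map $\Sp\to\Sp$ is holomorphic or anti-holomorphic according to the sign of its degree \cite{EL}. After a reflection of $\R^3$ we may assume that $q$ and $q_0$ are holomorphic. The line bundle $q^*T\Sp$ then has nonnegative degree, so its group $H^{0,1}$ vanishes. The rest of the paper proves Theorem \ref{T2}.

\subsection{Outline of proof}
In Section 2 we use Darboux coordinates centered at $q(\omega)$ to write \eqref{SL} as a quasilinear Hamiltonian perturbation of $ih_t=Hh$. In Section 3 we cut off the nonlinear part of the Hamiltonian near $r=0$ and $r=\infty$, and prove global estimates which are uniform in the cutoff. In Section 4 we construct the solution and find its asymptotics. The linear estimates are proved in Sections 5 and 6.

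\subsection{Main ideas and main linear estimates}
Since $q$ is holomorphic, $H$ is complex linear and self-adjoint. This was observed for smooth maps on the hyperbolic plane in \cite{LLOS}. To avoid a loss of derivatives we combine an energy identity and a Morawetz identity for the full time dependent linearized operator, as Li \cite{Li} does in the caloric gauge. We use no dispersive or Strichartz estimate. For large $r$, angular regularity gives the decay $r^{-1}$, and the Morawetz norm then controls all errors. This device comes from work on wave equations \cite{KSS,MS}. As $Q$ need not have any rotational symmetry, we measure angular regularity by the Jacobi operator of $q$.

Near the origin the errors have the same scaling as $H$. To absorb them we need pointwise smallness of $h$ and $r\nabla h$, which the energy does not give directly. We obtain it by reading the equation, at each fixed time, as an elliptic system on a cylinder with source $r^2h_t$. The neutral modes of this system are the Jacobi fields of $q$. They are tangent to a manifold of holomorphic maps, on which the tension field vanishes. This use of integrability is familiar from the static theory \cite{AS}. Here it bounds the pointwise norms at the singularity by the Morawetz norm, which closes the estimates and also gives \eqref{conv}.

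\medskip
{\bf Notations.} Implicit constants depend only on $q$ and the embedded target, unless a subscript indicates otherwise. All inner products $\la\cdot,\cdot\ra$ are real. Without a subscript they refer to $L^2(\R^3)$ or to the corresponding duality. We usually omit the dependence of nonlinear functions on $\omega$.

\section{Preliminaries on Darboux coordinates and function spaces}

\subsection{Hamiltonian form of the equation}
Let $E=q^*T\N$. Let $D_1,D_2,D_3$ be the covariant derivatives along the three rotation fields of $\Sp$, and put $D_0=1$, $Dh=(D_0h,\dots,D_3h)$. Then $\nabla_\omega h$ is a linear function of $Dh$, and $\nabla_\omega^*\nabla_\omega=-\sum_{k=1}^3D_k^2$.

Let $L$ be the Jacobi operator of $q$. It differs from $\nabla_\omega^*\nabla_\omega$ by a term of order zero. The energy of a map $v:\Sp\to\N$ equals $\int|\bar\partial_Jv|^2$ plus a homotopy invariant \cite[Section 2.2]{McS}. Taking the Hessian at $q$ gives $L=2\bar\partial^*\bar\partial$. Hence $L$ is nonnegative and complex linear. We write
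\[
\mathcal K=\ker L,\qquad \Lambda=(1+L)^{1/2},\qquad H=-\partial_r^2-\frac2r\partial_r+\frac{L}{r^2},
\]
and denote by $\Pi$ the orthogonal projection of $L^2(\Sp;E)$ onto $\mathcal K$.

\begin{Lemma}\label{Darboux}
There is a smooth map $\Phi$ from a neighborhood of the zero section of $E$ to $\N$, with $\Phi(\omega,0)=q(\omega)$ and $\partial_v\Phi(\omega,0)=1$, such that:
\begin{itemize}
\item[(i)] On each fibre, $\Phi$ pulls back the K\"ahler form $g(J\cdot,\cdot)$ to $\la i\,\cdot,\cdot\ra_{E}$. It pulls back $g$ to $\la(1+G(v))\cdot,\cdot\ra_E$, where $G(v)=O(|v|^2)$.
\item[(ii)] There is a smooth map $\mu$ from a neighborhood of $0$ in $\mathcal K$ to $\mathcal K^\perp\cap C^\infty$, with $\mu(c)=O(|c|^2)$, such that the holomorphic maps near $q$ are exactly the maps $\Phi(c+\mu(c))$.
\end{itemize}
\end{Lemma}
\begin{proof}
The metric and the K\"ahler form are parallel, so in normal coordinates at $q(\omega)$ they are constant up to $O(|v|^2)$. The error in the K\"ahler form has a radial primitive of size $O(|v|^3)$. Moser's argument \cite{Mo} removes it by a change of variables $v\mapsto v+O(|v|^3)$ which is smooth in $\omega$. This proves (i). By hypothesis, the linearization $\bar\partial$ of the Cauchy--Riemann equation at $q$ is onto, and its kernel is $\mathcal K$. The implicit function theorem and elliptic regularity give (ii).
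\end{proof}

Expand the energy density of $\Phi(h)$ on $\Sp$ to second order in $Dh$. The linear term integrates to zero because $q$ is harmonic. Thus the energy of $\Phi(h)$ exceeds that of $q$ by $\frac12\la Lh,h\ra_{\Sp}+\int_{\Sp}V(Dh)$, where $V$ is smooth and $V(U)=O(|U|^3)$. Put
\[
\mathcal V(h)=D^*\big(V'(Dh)\big),\qquad P(h,p)=\tfrac12\la G(h)p,p\ra_E .
\]
Holomorphic maps are harmonic, so
\begin{align}\label{integrable}
L\mu(c)+\mathcal V(c+\mu(c))=0.
\end{align}
For a function $\chi(r)$ with values in $[0,1]$, define
\[
\mathcal F(h)=\int_{\R^3}\chi\big(P(h,h_r)+r^{-2}V(Dh)\big)dx
\]
and consider the equation $ih_t=Hh+\mathcal F'(h)$, that is,
\begin{align}\label{eq}
ih_t=Hh-r^{-2}\partial_r\big(r^2\chi G(h)h_r\big)+\chi P_h(h,h_r)+r^{-2}\chi\mathcal V(h).
\end{align}
When $\chi=1$, the relative energy of $u=\Phi(h)$ is $\frac12\la Hh,h\ra+\mathcal F(h)$. Its derivative in the direction $\varphi$ is $-\int g(\tau(u),\partial_v\Phi\,\varphi)$, while $\int g(Ju_t,\partial_v\Phi\,\varphi)=\la ih_t,\varphi\ra$ by Lemma \ref{Darboux}. So for $\chi=1$, equation \eqref{eq} is equivalent to \eqref{SL} on $x\neq0$.

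\subsection{Function spaces}
Let $\Hh^1$ be the space of sections with $\varphi,\varphi_r,r^{-1}\Lambda\varphi\in L^2(\R^3)$, and let $\Hh^{-1}$ be its dual. Smooth sections with compact support in $\R^3\setminus\{0\}$ are dense in $\Hh^1$. By Hardy's inequality, $\Hh^1$ is the space of $H^1$ sections of $Q^*T\N$, and
\begin{align}\label{Hardy}
\la H\varphi,\varphi\ra\sim\|\varphi_r\|^2_{L^2}+\|r^{-1}D\varphi\|_{L^2}^2 .
\end{align}
We regard $H$ as the self-adjoint operator with form domain $\Hh^1$. It commutes with $\Lambda$. Put $\|\varphi\|^2_{\Hh^1}=\la(1+H)\varphi,\varphi\ra$ and
\[
\|\varphi\|_{LE}^2=\int_{\R^3}\frac{|\varphi_r|^2+r^{-2}|\varphi|^2}{(1+r)^{5/4}}dx+\int_0^\infty\frac{\la L\varphi,\varphi\ra_{\Sp}}{1+r}dr .
\]
The Fr\'echet space $\mathcal S=\bigcap_k\operatorname{Dom}(H+\Lambda^2)^k$ contains $C_c^\infty(\R^3\setminus\{0\})$, and embeds in $C^\infty(\R^3\setminus\{0\})$ by elliptic regularity.

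At fixed $(t,r)$ we write
\[
|U|_l^2=\sum_{j+k\le l}\|\Lambda^k\partial_t^jU\|_{L^2(\Sp)}^2 .
\]
Thus $|U|_3$ is the norm of the jet $(U,U_t,U_{tt},U_{ttt})$ in $\mathcal A=H^3\times H^2\times H^1\times L^2$. On $\Sp$ we have the product rule
\begin{align}\label{prod}
H^k\cdot H^l\subset H^n\qquad\text{if }0\le n\le\min(k,l),\quad k+l-n\ge2 .
\end{align}
Hence $|UW|_3\lesssim|U|_3|W|_3$, and smooth fibre preserving maps act smoothly on a small ball of $\mathcal A$. Also $\|U\|_{C^1(\Sp)}+\|U_t\|_{L^\infty(\Sp)}\lesssim|U|_3$.

From now on $Z$ ranges over the operators $\Lambda^k\partial_t^j$ with $j+k\le4$. By \cite{Se}, $\Lambda$ is a classical pseudodifferential operator with the scalar principal symbol of $\sqrt{-\Delta_{\Sp}}$. Rotations preserve this symbol, so $[D_l,\Lambda^k]$ has order $k-1$. We also use Calder\'on's commutator estimate \cite{Ca}, \cite[Section 3.6]{Ta}: for a real linear bundle map $M$,
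\begin{align}\label{Cal}
\|[\Lambda,M]\|_{L^2\to L^2}\lesssim\|M\|_{C^1}.
\end{align}

\begin{Lemma}\label{rem}
Let $F$ be a smooth fibre preserving map between sums of copies of $E$, defined near the zero section. Then
\[
R_Z[F](U):=Z\big(F(U)\big)-F'(U)ZU
\]
defines a smooth map from a small ball of $\mathcal A$ to $L^2(\Sp)$. If $F$ vanishes to some order in a group of its variables, or is a homogeneous polynomial in them, then the same is true of $R_Z[F]$.
\end{Lemma}
\begin{proof}
Only the case $j+k=4$ needs an argument. Let $M=F'(U)\in\mathcal A$. For $1\le k\le3$ we have
\[
\|[\Lambda^k,M]f\|_{L^2}\lesssim\|M\|_{H^3}\|f\|_{H^{k-1}}.
\]
For $k=1$ this is \eqref{Cal}. For $k=2$ it follows from \eqref{prod}, since $\Lambda^2$ is a differential operator. For $k=3$ write $[\Lambda^3,M]=\Lambda[\Lambda^2,M]+[\Lambda,M]\Lambda^2$ and use both.

If $j\ge1$, then
\[
R_Z[F](U)=[\Lambda^k,M]\partial_t^jU+\sum_{l=1}^{j-1}\binom{j-1}{l}\Lambda^k\big(\partial_t^lM\,\partial_t^{j-l}U\big).
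\]
The first term vanishes if $k=0$, and otherwise $\partial_t^jU\in H^{k-1}$. The products in the sum lie in $H^{3-l}\cdot H^{k-1+l}\subset H^k$.

If $j=0$, write $\Lambda^4=\sum_{l=0}^3B_lD_l$, where $B_l=-\Lambda^2D_l$ for $l\ge1$ and $B_0$ has order two. We have $D_l(F(U))=MD_lU+F_l(U)$ with $F_l$ smooth. Hence $R_Z[F](U)=\sum_l([B_l,M]D_lU+B_lF_l(U))$, which lies in $L^2$ by \eqref{prod}. The remaining assertions follow from these formulas.
\end{proof}

\section{Proof of Theorem \ref{T2}, Part I. Estimates for the truncated flow}

Fix a smooth nondecreasing function $\chi_*$ which equals $0$ on $(0,1]$ and $1$ on $[2,\infty)$. In this section $0<\eta\le\frac1{10}$ and
\[
\chi(r)=\chi_\eta(r)=\chi_*(r/\eta)\big(1-\chi_*(\eta r)\big),\qquad \operatorname{supp}\chi\subset I_\eta:=[\eta,2/\eta].
\]
The functions $(r\partial_r)^k\chi$ are bounded uniformly in $\eta$. We also fix a smooth function $\zeta(r)$ which equals $1$ for $r\le1/e$ and $0$ for $r\ge1$.

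\subsection{Bootstrap}
To a function $h$ we associate the following functions of $(t,r)$:
\begin{gather*}
a=|Dh|_3,\qquad b=|h_r|_3,\qquad \alpha=|h|_4,\qquad\beta=|h_r|_4,\\
\gamma^2=\sum_Z\la LZh,Zh\ra_{\Sp},\qquad \alpha_+=|\Lambda h|_4=(\alpha^2+\gamma^2)^{1/2}.
\end{gather*}
We also define four functions of $t$:
\begin{gather*}
\bE^2=\sum_Z\|Zh\|_{\Hh^1}^2,\qquad \bX^2=\sum_Z\|Zh\|_{LE}^2,\\
\bA=\sup_{\eta\le r\le1}(a+rb),\qquad \bB=\sup_{I_\eta}a+\|b\|_{L^2(I_\eta,r^2dr)} .
\end{gather*}
Since $\alpha(r)^2\le2\int_r^\infty\alpha\beta\,dr'$, we have
\begin{align}\label{basic}
a\lesssim\alpha\lesssim\bE/r,\qquad b\le\beta,\qquad\bX\lesssim\bE .
\end{align}

A \emph{regular solution} on $[0,T]$ is a solution of \eqref{eq} with $h(0)\in\mathcal S$ and $Zh\in L^\infty([0,T];\Hh^1)$ for all $Z$. By the equation, each $Zh$ is then weakly continuous in $\Hh^1$. The time derivatives at $t=0$ are determined recursively by \eqref{eq} and belong to $\mathcal S$.

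\begin{Proposition}\label{main}
There are $\epsilon_1,\epsilon_2>0$, independent of $\eta$ and $T$, with the following property. Let $h$ be a regular solution on $[0,T]$ with $\bB\le\epsilon_1$, and suppose that $\bE(0)+\bA(0)\le\epsilon\le\epsilon_2$. Then
\begin{align}\label{mainest}
\sup_{t}\bE+\|\bX\|_{L^2_t}+\sup_{t,r}(a+rb)+\Big\|\sup_{r\le1}(a+rb)\Big\|_{L^2_t}\lesssim\epsilon .
\end{align}
\end{Proposition}

For the rest of this section $h$ is a regular solution with $\bB\le\epsilon_1$, and $\epsilon_1$ is small.

\subsection{Radial derivatives}
Put $b_1=\|h_{rr}\|_{L^\infty(\Sp)}+b^2$ and $\beta_1=|h_{rr}|_3$.

\begin{Lemma}\label{radial}
We have
\begin{align}\label{hrr}
\beta_1\lesssim\alpha+\frac br+\frac{\alpha_+}{r^2}+\chi ab^2,\qquad b_1\lesssim a+\frac br+\frac a{r^2}+b^2 .
\end{align}
Moreover $rb\lesssim\bE$ for $r\ge1$, and $b\lesssim_\eta\bE$ on $I_\eta$. The function $\bA$ is continuous.
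\end{Lemma}
\begin{proof}
At each time, \eqref{eq} holds in $L^1_{loc}(dr;\mathcal A)$, and $1+\chi G(h)$ is invertible in $\mathcal A$. We solve for $h_{rr}$. Since $|h_t|_3\le\alpha$ and $|Lh|_3+\chi|\mathcal V(h)|_3\lesssim\alpha_+$, we get the first bound. The second follows by estimating the same expression in $H^2(\Sp)$.

Next, $b(r)\le\int_r^{r+1}(b+\beta_1)dr'$. By Cauchy--Schwarz and $\int\chi b^2r^2dr\le\epsilon_1\bE$, this gives both bounds for $b$. It follows that the $t$ and $r$ derivatives of $(Dh,h_r)$ lie in $L^\infty_tL^2(I_\eta;\mathcal A)$. By interpolation, $(Dh,h_r)$ is H\"older continuous from $[0,T]\times I_\eta$ to $\mathcal A$.
\end{proof}

\subsection{Estimates near the singular point}
Let $s=\log r$ and decompose
\[
h=c+\chi\mu(c)+z,\qquad c=\Pi h,\quad z\in\mathcal K^\perp .
\]
We multiply \eqref{eq} by $r^2$ and use \eqref{integrable}. This gives
\begin{align}\label{cyl}
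-c_{ss}-c_s-z_{ss}-z_s+Lz=ie^{2s}h_t+\mathcal R,
\end{align}
where
\begin{align*}
\mathcal R={}&(\partial_s+1)\big(\partial_s(\chi\mu(c))+\chi G(h)h_s\big)-\chi P_h(h,h_s)\\
&-\chi\big(\mathcal V(h)-\mathcal V(c+\mu(c))\big).
\end{align*}
Define
\[
y=|c_s|_3+|c_{ss}|_3+|z_{ss}|_3+|\Lambda z_s|_3+|\Lambda^2z|_3,\qquad \|y\|_{\ell}=\sum_{n}\|y\|_{L^2([n,n+1],ds)} .
\]
The undifferentiated $c$ does not occur in $y$. In the next lemma the sums run over the half line $s\le0$.

\begin{Lemma}\label{core}
At any time at which $\bA\le\epsilon_1$, we have
\[
\sup_{r\le1}(a+rb)+\|y\|_\ell\lesssim\bX .
\]
\end{Lemma}
\begin{proof}
Let $\mathbf 1_\eta$ be the indicator function of $\eta\le r\le2\eta$. This is an interval of length $\log2$ in $s$. The function $\mathcal R$ vanishes for $r\le\eta$. For $\eta\le r\le1$ we have $|c|_3+|c_s|_3\lesssim\bA$, so the first two $s$ derivatives of $\chi\mu(c)$ are $O(\bA y+\bA^2\mathbf 1_\eta)$. In particular $|h_s|_3+|h_{ss}|_3\lesssim y+\bA^2\mathbf 1_\eta$.

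The operator $\mathcal V$ is quasilinear of second order and vanishes quadratically at $0$. Also $|\Lambda^2(c+\mu(c))|_3\lesssim\bA$, because $\mathcal K$ has finite dimension. Hence
\[
|\mathcal V(h)-\mathcal V(c+\mu(c))|_3\lesssim\bA\,\big|\Lambda^2\big(z-(1-\chi)\mu(c)\big)\big|_3 .
\]
Altogether,
\begin{align}\label{R}
|\mathcal R|_3\lesssim\bA y+\bA^2\mathbf 1_\eta\qquad(r\le1).
\end{align}

By \eqref{hrr}, $y$ is locally square integrable, and the $L^2([-1,0])$ norm of $y+|c|_3$ is $O(\bX)$. Since $\int_{s\le0}\alpha^2e^sds\lesssim\bX^2$, we also have $\|e^{2s}|h_t|_3\|_\ell\lesssim\bX$.

We apply Lemma \ref{cyllemma} to $v=\zeta(c+z)$. Its growth condition holds because $Zh\in\Hh^1$. The source has finite norm because $\mathcal R=0$ for $r\le\eta$. We conclude that $\|y\|_\ell$ is finite and that
\[
\|y\|_\ell\lesssim\bX+\bA\|y\|_\ell+\bA^2 .
\]
Integrating $c_s$ from the interval $[-1,0]$ gives $\sup|c|_3\lesssim\bX+\|y\|_\ell$. The Sobolev inequality in $s$ gives $\sup(|c_s|_3+|\Lambda z|_3+|z_s|_3)\lesssim\|y\|_\ell$. Therefore $\sup_{r\le1}(a+rb)+\|y\|_\ell\lesssim\bX+\bA^2$. The left side is at least $\bA$, so the last term can be absorbed.
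\end{proof}

\subsection{The differentiated equation}
Let $Z=\Lambda^k\partial_t^j$ and $\xi=Zh$. We test \eqref{eq} with $\Lambda^k\varphi$ and differentiate $j$ times in $t$. The result is
\begin{align}\label{lin}
i\xi_t=H\xi+\Qq_Z'(t;\xi).
\end{align}
Here $\Qq_Z(t;\varphi)=\int\Theta\,dx$ and, with $W=(\varphi,\varphi_r)$,
\[
\Theta=\chi\Big(\tfrac12P''(h,h_r)[W,W]+f\cdot W\Big)+\frac{\chi}{r^2}\Big(\tfrac12V''(Dh)[D\varphi,D\varphi]+\tilde f\cdot D\varphi\Big).
\]
The linear coefficients are $f=(f_h,f_p)=R_Z[P'](h,h_r)$ and
\[
\tilde f=R_Z[V'](Dh)+V''(Dh)[Z,D]h+\Big(\sum_{l=1}^3[D_l,\Lambda^k]^*\partial_t^j\big(V_{U_l}(Dh)\big),0,0,0\Big).
\]
By Lemma \ref{rem}, $f$ is a smooth $L^2(\Sp)$ valued function of $(h,h_r)\in\mathcal A$. Its component $f_p$ is linear in $h_r$ and vanishes to second order in $h$. Its component $f_h$ is quadratic in $h_r$ and vanishes to first order in $h$. Since $[D_l,\Lambda^k]$ has order $k-1$, $\tilde f$ is a smooth $L^2(\Sp)$ valued function of $Dh\in\mathcal A$, and it vanishes to second order.

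The chain rule now gives the following bounds, up to constants. The Hessians are measured in $L^\infty(\Sp)$, and $f,\tilde f$ in $L^2(\Sp)$.
\begin{equation}\label{table}
\begin{array}{c|c|c|c}
&\text{size}&\partial_t&\partial_r\\ \hline
P_{pp}&a^2&a^2&ab\\
P_{hp}&ab&ab&b^2+ab_1\\
P_{hh}&b^2&b^2&bb_1\\
V''&a&a&b\\
f_p&a^2b&a^2\beta+ab\alpha&ab^2+a^2\beta_1\\
f_h&ab^2&ab\beta+b^2\alpha&b^3+ab\beta_1\\
\tilde f&a^2&a\alpha_+&a\beta
\end{array}
\end{equation}
Together with Lemma \ref{radial}, these bounds show that Proposition \ref{identities} applies to \eqref{lin}.

Let $\kappa=a\beta+b\alpha$, and let $\dot\Qq_Z$ be the Morawetz error defined in \eqref{Qdot}. From \eqref{table}, \eqref{weights}, $a\lesssim\alpha$ and $b\le\beta$ we obtain
\begin{align}
|\Qq_Z(\xi)|+|(\partial_t\Qq_Z)(\xi)|+|\la\Qq_Z'(\xi),i\xi\ra|&\lesssim\int_{I_\eta}\Gamma_0\,r^2dr,\label{err0}\\
|\dot\Qq_Z(\xi)|&\lesssim\int_{I_\eta}(\Gamma_0+\Gamma_1)\,r^2dr,\label{err1}
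\end{align}
where
\begin{align*}
\Gamma_0&=\kappa^2+r^{-2}a\alpha_+^2,\\
\Gamma_1&=a\alpha\kappa+\min(r,1)\Big(\kappa(b\beta+b_1\alpha+a\beta_1)+r^{-2}(b\alpha_+^2+a\beta\alpha_+)\Big).
\end{align*}
The term $a\alpha\kappa$ comes from $\tilde m'\varphi$ in \eqref{Qdot}. The rest of $\Gamma_1$ comes from the last column of \eqref{table}. The proof of \eqref{err0} does not use the equation.

\begin{Lemma}\label{errors}
If $\bE\lesssim\epsilon_1$ and $\bA\le\epsilon_1$, then
\begin{align}\label{errest}
\int_{I_\eta}(\Gamma_0+\Gamma_1)r^2dr\lesssim\epsilon_1\bX^2 .
\end{align}
Moreover, for $\|\varphi\|_{\Hh^1}\le\epsilon_1$,
\begin{align}\label{dual}
|\la\Qq_Z'(\xi),\varphi\ra|\lesssim\epsilon_1\big(\bX^2+\|\varphi\|_{LE}^2\big).
\end{align}
\end{Lemma}
\begin{proof}
By Lemma \ref{radial} we have $a+rb\lesssim\epsilon_1$ on $I_\eta$. Then \eqref{hrr} gives
\[
b\beta+b_1\alpha+a\beta_1\lesssim a\alpha+\epsilon_1\big(r^{-1}\beta+r^{-2}\alpha_+\big).
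\]

{\bf Step 1. The region $r\le1$.} Here $\kappa\lesssim\epsilon_1(\beta+\alpha/r)$. Hence $\Gamma_0+\Gamma_1\lesssim\epsilon_1(\beta^2+r^{-2}\alpha_+^2)$, whose integral is $O(\epsilon_1\bX^2)$.

{\bf Step 2. The region $r\ge1$.} Here $a\lesssim\alpha\lesssim\epsilon_1/r$, $b\lesssim\min(\beta,\epsilon_1/r)$ and $\kappa\lesssim\alpha\beta$. Using $b\alpha_+^2\le\beta\alpha^2+b\gamma^2$, we get
\[
\Gamma_0+\Gamma_1\lesssim r^{-2}\alpha^3+\alpha^3\beta+\epsilon_1\big(r^{-2}\beta^2+r^{-4}\alpha^2+r^{-3}\gamma^2\big).
\]
The last group contributes $O(\epsilon_1\bX^2)$. For the first two terms, fix a dyadic number $R\ge1$ and put
\[
n_0=\|r\alpha\|_{L^2([R,2R],dr)},\qquad n_1=\|r\beta\|_{L^2([R,2R],dr)}+n_0/R .
\]
Then $n_0\lesssim\min(\epsilon_1,R^{13/8}\bX)$ and $n_1\lesssim R^{5/8}\bX$. Since $|\partial_r\alpha|\le\beta$, we have $(r\alpha)^2\lesssim n_0n_1$ on $[R,2R]$. Therefore
\begin{align*}
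\int_R^{2R}r^{-2}\alpha^3\,r^2dr&\lesssim R^{-3}n_0^{5/2}n_1^{1/2}\lesssim\epsilon_1R^{-1/4}\bX^2,\\
\int_R^{2R}\alpha^3\beta\,r^2dr&\lesssim R^{-2}n_0^2n_1^2\lesssim\epsilon_1^2R^{-3/4}\bX^2 .
\end{align*}
Summing in $R$ proves \eqref{errest}.

{\bf Step 3.} For \eqref{dual}, add $\varphi$ to the list of functions $Zh$ in the definitions of $\alpha,\beta,\gamma,\alpha_+,\bE,\bX$. The left side of \eqref{dual} is bounded by the integral of the enlarged $\Gamma_0$, and Steps 1 and 2 apply unchanged.
\end{proof}

\subsection{Proof of Proposition \ref{main}}
By Proposition \ref{identities}, the function
\[
\sum_Z\Big(\tfrac12\|Zh\|_{\Hh^1}^2+\Qq_Z(t;Zh)\Big)
\]
agrees, at $t=0$ and at almost every $t$, with a Lipschitz function $\mathcal M(t)$.

Suppose that $\bA\le\epsilon_1$. For $r\le1$ we have $\kappa\lesssim\epsilon_1(\beta+\alpha/r)$. For $r\ge1$ we use $\bB\le\epsilon_1$ and $\alpha\lesssim\bE$. Then \eqref{err0} gives $|\Qq_Z(Zh)|\lesssim\epsilon_1\bE^2$. Thus, on a time interval where $\bA\le\epsilon_1$, we have $\mathcal M\sim\bE^2$ almost everywhere. By weak continuity, $\bE^2\lesssim\mathcal M$ everywhere on that interval.

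Both $\bA$ and $\mathcal M$ are continuous. Let $[0,T']$ be the largest interval on which
\begin{align}\label{boot}
\bA\le\epsilon_1,\qquad\mathcal M\le\epsilon_1^2 .
\end{align}
If $\epsilon_2\ll\epsilon_1$, then $T'>0$. On $[0,T']$, Proposition \ref{identities}, \eqref{err0}, \eqref{err1} and Lemma \ref{errors} yield
\[
\sup\mathcal M\lesssim\epsilon^2+\epsilon_1\int\bX^2dt,\qquad\int\bX^2dt\lesssim\sup\mathcal M+\epsilon_1\int\bX^2dt .
\]
For small $\epsilon_1$ this gives $\sup\mathcal M+\int\bX^2dt\lesssim\epsilon^2$. Lemma \ref{core} then gives $\bA\lesssim\bX\lesssim\epsilon$. These bounds improve \eqref{boot}, so $T'=T$. The remaining bounds in \eqref{mainest} follow from \eqref{basic} and Lemmas \ref{radial} and \ref{core}. \qed

\section{Proof of Theorem \ref{T2}, Part II. Existence and asymptotic behavior}

\subsection{Data for the truncated flow}
Write $u_0=\Phi(h_0)$. Evaluating \eqref{data} at $r=1$ shows that $\|q_0-q\|_{C^9}\lesssim\epsilon$. So $q_0=\Phi(\bar h)$, where $\bar h=c_0+\mu(c_0)$ and $|c_0|\lesssim\epsilon$. Up to a constant, the bounds \eqref{data} hold for $h_0-\bar h$ on $r\le1$ and for $h_0$ on $r\ge1$. The section $\bar h$ is no longer stationary once the nonlinearity is cut off, so we first correct it.

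\begin{Lemma}\label{static}
Equation \eqref{eq} with $\chi=\chi_*$ has a time independent solution $h_*$ such that $|(r\partial_r)^j\nabla_\omega^kh_*|\lesssim_{j,k}\epsilon$, and $h_*\to\bar h$ uniformly on $\Sp$ as $r\to\infty$.
\end{Lemma}
\begin{proof}
We solve \eqref{cyl} with $h_t=0$ on the whole line $s\in\R$. The unknown is $(c_s,z)$ in the ball $\|y\|_\ell\le\epsilon$, and $c=c_0-\int_s^\infty c_s\,ds'$. On this ball $|Dh|_3+|h_s|_3\lesssim\epsilon$, so the proof of \eqref{R} gives $\||\mathcal R|_3\|_\ell\lesssim\epsilon^2$.

There are two kinds of terms in $\mathcal R$. Those of the first kind are linear in one of the entries of $y$, with a coefficient which is smooth in $(c,c_s,Dz,z_s)$ and vanishes at $0$. The others are supported in $1\le r\le2$, are smooth in the same variables, and vanish quadratically. Hence $\mathcal R$ has Lipschitz constant $O(\epsilon)$ on the ball. Lemma \ref{cyllemma} and the contraction principle give a solution $h_*$, which tends to $\bar h$.

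Its $C^1$ norm on the cylinder is $O(\epsilon)$. After division by $1+\chi_*G(h_*)$, the equation expresses $(\partial_s^2-\nabla_\omega^*\nabla_\omega)h_*$ as a smooth function of $h_*$ and its first derivatives, which vanishes at $0$. Interior elliptic estimates give the higher bounds.
\end{proof}

Define
\[
h_0^\eta=\chi_\eta\,(h_0-\zeta\bar h)+\zeta\,h_*(r/\eta,\omega).
\]
Then $h_0^\eta\to h_0$ locally uniformly on $r>0$ as $\eta\to0$. For every $k$ we have $\Lambda^kh_0^\eta\in\Hh^1$, and $Hh_0^\eta\in C_c^\infty(\R^3\setminus\{0\})$. So $h_0^\eta\in\mathcal S$. We claim that for this datum, uniformly in $\eta$,
\begin{align}\label{init}
\bE(0)+\bA(0)+\bB(0)\lesssim\epsilon .
\end{align}

Let $\varrho=r/(1+r)$. By induction, \eqref{eq} gives $\partial_t^jh=\varrho^{-2j}F_j$, where $F_j$ is a smooth function of $r$, $\omega$ and the derivatives $(\varrho\partial_r)^l\nabla_\omega^kh$ with $l+k\le2j$. It vanishes when $h=0$. Its derivatives, taken with $\varrho\partial_r$ in the variable $r$, are bounded uniformly in $\eta$. For $j\ge1$ and $r\le1/e$ it also vanishes on $h_*(r/\eta,\omega)$, which differs there from $h_0^\eta$ by $\chi_\eta(h_0-\bar h)$. Thus \eqref{data} gives
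\[
|(\varrho\partial_r)^l\nabla_\omega^k\partial_t^jh(0)|\lesssim\epsilon(1+r)^{-2},\qquad l+k+2j\le9 .
\]
Since $r^{-1}$ is locally square integrable on $\R^3$, \eqref{init} follows.

\subsection{Global existence}

\begin{Lemma}\label{exist}
If $\epsilon_0$ is small, then for every $\eta$ and $T$ equation \eqref{eq} with $\chi=\chi_\eta$ has a regular solution on $[0,T]$ with datum $h_0^\eta$. It satisfies \eqref{mainest}.
\end{Lemma}
\begin{proof}
{\bf Step 1.} Let $\mathbf P_n=\mathbf 1_{[0,n]}(H)\mathbf 1_{[0,n]}(\Lambda)$. On the range of $\mathbf P_n$ consider the ordinary differential equation
\[
ih^n_t=Hh^n+\mathbf P_n\mathcal F'(h^n),\qquad h^n(0)=\mathbf P_nh_0^\eta .
\]
Since $\chi$ has compact support in $(0,\infty)$, $\mathcal F'$ is smooth from a neighborhood of $h_0^\eta$ in $\mathcal S$ to $\mathcal S$. Also $\mathbf P_n\to1$ strongly on $\mathcal S$. So the time derivatives of $h^n$ at $t=0$ converge in $\mathcal S$, and \eqref{init} holds for $h^n$ when $n$ is large. Let $T_n\le T$ be the largest time up to which $h^n$ exists and satisfies $\bB\le\epsilon_1$.

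The function $Zh^n$ solves \eqref{lin} with $\mathbf P_n$ applied to the right side. Since $\partial_tZh^n$ and $iZh^n$ lie in the range of $\mathbf P_n$, the identities \eqref{mass} and \eqref{energy} still hold. We have $\sup_{I_\eta}\alpha^2\le\bE^2+C_\eta\sum\|Zh^n\|_{L^2}^2$. Hence the right side of \eqref{err0} is at most $C\epsilon_1\bE^2+C_\eta\sum\|Zh^n\|^2_{L^2}$.

We add a large multiple of \eqref{mass} to \eqref{energy} and apply Gronwall's inequality. This gives $\bE\le K$ on $[0,T_n]$, where $K$ depends on $\eta$ and $T$ but not on $n$. So $h^n$ extends beyond $T_n$, and $\bB(T_n)=\epsilon_1$ if $T_n<T$.

{\bf Step 2.} On $I_\eta$, the functions $\partial_tDh^n$, $\partial_rDh^n$, $\Lambda Dh^n$ and $\partial_th^n_r$ are bounded in $L^\infty_tL^2_r\mathcal A$. Hence $Dh^n$ is uniformly H\"older continuous in $(t,r)$, with values in a compact subset of $\mathcal A$. Also $\bB$ is H\"older continuous in $t$, uniformly in $n$. In particular, along a subsequence, $T_n\to T_*>0$.

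Let $N_n$ be the $L^2$ norm of $h^n_{rr}$ on $\{|x|\in I_\eta\}$. The equation and the Sobolev inequality in $r$ give
\[
N_n\le C_{K,\eta}+\|\mathcal F'(h^n)\|_{L^2}\le C\epsilon_1N_n+C_{K,\eta}(1+N_n^{1/2}).
\]
So $N_n$ is bounded, and $h_r^n$ is precompact in $C([0,T'];L^2(I_\eta\times\Sp))$ for each $T'<T_*$. Interpolation with the bound on $\bE$, first in $\omega$ and then in $t$, makes it precompact in $C([0,T'];L^2(I_\eta;\mathcal A))$.

{\bf Step 3.} A subsequence therefore converges to a regular solution $h$ on each $[0,T']$, and the functions $\bB$ converge uniformly. Proposition \ref{main} and \eqref{init} give $\bB\lesssim\epsilon$ for $h$. By the uniform H\"older continuity, $h^n$ satisfies $\bB(T_n)\le C\epsilon+o(1)<\epsilon_1$. Hence $T_n=T$ for large $n$ in the subsequence, and the limit exists on $[0,T]$.
\end{proof}

We now take $T=1/\eta$ and let $\eta\to0$. By \eqref{mainest} and \eqref{hrr}, the derivatives of $(Dh,h_r)$ in $t$, $r$ and $\omega$ are bounded in $L^\infty_tL^2_{loc}(dr;\mathcal A)$, uniformly in $\eta$. Along a subsequence, $(Dh,h_r)$ thus converges in $\mathcal A$, locally uniformly on $[0,\infty)\times(0,\infty)$.

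The limit $h$ solves \eqref{eq} with $\chi=1$ and $h(0)=h_0$. By lower semicontinuity it satisfies \eqref{mainest} on $[0,\infty)$. It also satisfies $\|y\|_\ell\lesssim\epsilon$ on $s\le0$ at every time, where now $h=c+\mu(c)+z$.

Put $u=\Phi(h)$. Then \eqref{bound} follows from \eqref{mainest}. The functions $h_t$, $D^2h$ and $Dh_r$ are continuous for $r>0$, and by the equation so is $h_{rr}$. Hence $u$ is a classical solution there. Since $|\nabla u|\lesssim r^{-1}$ and $u_t$ is bounded, cutting off test functions near $x=0$ shows that $u$ is a weak solution on all of $\R^3$.

By density, \eqref{eq} holds in $\Hh^{-1}$. Pairing it with $h_t\in\Hh^1$ proves that the relative energy is conserved. Finally, $\|y\|_\ell<\infty$ implies that $c$ has a limit and that $z\to0$ in $H^4(\Sp)$ as $s\to-\infty$. By Lemma \ref{Darboux}, $u(t,r\,\cdot)$ converges in $C^2$ to a holomorphic map.

\subsection{Uniqueness}
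Let $\Phi(h)$ and $\Phi(\tilde h)$ be weak solutions with the same datum, for which the left side of \eqref{bound} is at most $\delta_0$. Both $h$ and $\tilde h$ solve \eqref{eq} with $\chi=1$ in $\Hh^{-1}$. Their difference $d=h-\tilde h$ solves
\[
id_t=(H+B(t))d,\qquad B(t)=\int_0^1\mathcal F''(\tilde h+\theta d)\,d\theta .
\]
The operator $B$ is symmetric. By \eqref{Hardy} and the pointwise bounds contained in $\|\cdot\|_*$,
\[
|\la B\varphi,\varphi\ra|+|\la B_t\varphi,\varphi\ra|\lesssim\delta_0\la H\varphi,\varphi\ra .
\]
Pairing the equation with $d_t\in\Hh^1$ gives $\frac d{dt}\la(H+B)d,d\ra=\la B_td,d\ra$. For small $\delta_0$, Gronwall's inequality yields $d=0$.

\subsection{Convergence in $L^\infty$}
Let $\delta_R(t)=\sup_{|x|\le R}|Dh(t,x)|$. We have $\sup_{1\le r\le R}\alpha\lesssim_R\bX$, so $\delta_R\in L^2(0,\infty)$ by \eqref{mainest}. It is also Lipschitz, because $|Dh_t|\lesssim a\lesssim\epsilon$. Hence $\delta_R(t)\to0$. For $|x|\ge R$ we have $|Dh|\lesssim\epsilon/R$ by \eqref{basic}. Therefore
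\begin{align}\label{Dh}
\lim_{t\to\infty}\|Dh(t)\|_{L^\infty(\R^3)}=0,
\end{align}
which proves \eqref{conv}.

\subsection{Resolution in the energy space}
Let $\xi=h$ or $\xi=h_t$. Equation \eqref{lin} holds for $\xi$ with $\chi=1$. So does \eqref{dual}, whose proof only used the smallness of $\bE$ and of $a+rb$.

Let $\|\varphi_0\|_{\Hh^1}\le1$ and $\varphi=e^{-itH}\varphi_0$. Proposition \ref{identities} with $\Qq=0$ gives $\int_0^\infty\|\varphi\|^2_{LE}dt\lesssim1$. We apply \eqref{dual} to $\lambda\varphi$, where $0<\lambda\le\epsilon_1$, and use Duhamel's formula:
\[
\big|\la e^{it_2H}\xi(t_2)-e^{it_1H}\xi(t_1),i\varphi_0\ra\big|\lesssim\lambda^{-1}\int_{t_1}^{t_2}\bX^2dt+\lambda .
\]
Choosing first $\lambda$ small and then $t_1$ large, we see that $e^{itH}h$ and $e^{itH}h_t$ converge in $\Hh^{-1}$ as $t\to\infty$.

Since $r|h_r|\lesssim\epsilon$, we have $\|\mathcal F'(h)\|_{\Hh^{-1}}\lesssim\|Dh\|_{L^\infty}\|h\|_{\Hh^1}$, which tends to $0$ by \eqref{Dh}. Hence
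\[
(1+H)e^{itH}h=e^{itH}\big(h+ih_t-\mathcal F'(h)\big)
\]
converges in $\Hh^{-1}$. That is, $e^{itH}h(t)$ converges in $\Hh^1$ to some $h_+$. Finally, $\Phi(v)-q-v$ vanishes to second order in $v$. So $\|u-Q-h\|_{H^1}\lesssim\|h\|_{L^\infty}\|h\|_{\Hh^1}\to0$. This proves \eqref{scat} and completes the proof of Theorem \ref{T2}. \qed

\section{Energy and Morawetz estimates}

Let $\Qq(t;\varphi)=\int\Theta(t,r,\omega;D\varphi,\varphi_r)dx$, where $\Theta$ is the sum of a real quadratic form and a real linear form in $(D\varphi,\varphi_r)$. We assume that:
\begin{itemize}
\item $\Theta$ vanishes for $r$ outside a compact subset of $(0,\infty)$;
\item the quadratic coefficients and their first derivatives in $t$ and $r$ are bounded;
\item the linear coefficients and their first derivatives in $t$ and $r$ belong to $L^\infty_tL^2_x$.
\end{itemize}
Put
\[
m=1-(1+r)^{-1/4},\qquad\tilde m=\frac{m'}2+\frac mr,\qquad Y=m\partial_r+\tilde m .
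\]
Then $Y$ is skew-symmetric on $L^2(\R^3)$, and
\begin{align}\label{weights}
m\sim\min(r,1),\qquad m'+m/r+|\tilde m'|\lesssim1 .
\end{align}
For smooth $\varphi$, an integration by parts shows that $\la\Qq'(\varphi),Y\varphi\ra$ equals
\begin{align}\label{Qdot}
\dot\Qq(\varphi):=\int\Big(-r^{-2}\partial_r(r^2m\Theta)+\Theta'\big[\tilde mD\varphi,\ (m'+\tilde m)\varphi_r+\tilde m'\varphi\big]\Big)dx .
\end{align}
Here $\partial_r$ acts only on the explicit dependence on $r$, and $\Theta'$ is the differential in $(D\varphi,\varphi_r)$. This expression is continuous on $\Hh^1$.

\begin{Proposition}\label{identities}
Let $\xi\in L^\infty([0,T];\Hh^1)$ solve $i\xi_t=H\xi+\Qq'(t;\xi)$. Then, in distributions,
\begin{align}
\frac d{dt}\,\tfrac12\|\xi\|_{L^2}^2&=\la\Qq'(\xi),i\xi\ra,\label{mass}\\
\frac d{dt}\Big(\tfrac12\la H\xi,\xi\ra+\Qq(t;\xi)\Big)&=(\partial_t\Qq)(\xi).\label{energy}
\end{align}
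If $H\xi(0)+\Qq'(0;\xi(0))\in\Hh^1$, then \eqref{energy} can be integrated from $0$ to almost every $t$. Moreover
\begin{align}\label{Mor}
\int_0^T\|\xi\|_{LE}^2dt\lesssim\sup_t\|\xi\|_{\Hh^1}^2+\int_0^T|\dot\Qq(\xi)|dt,
\end{align}
with a constant independent of $\Qq$ and $T$.
\end{Proposition}
\begin{proof}
Write the equation as $i\xi_t=S(t)\xi+F(t)$. Here $S(t):\Hh^1\to\Hh^{-1}$ is real linear and symmetric, $F(t)\in\Hh^{-1}$, and both are Lipschitz in $t$.

{\bf Step 1. Mass and energy.} Pair the equation with $i\xi$. Since $H$ is complex linear and self-adjoint, $\la H\xi,i\xi\ra=0$. This gives \eqref{mass}.

Let a superscript $\delta$ denote mollification in $t$, and put $F_\delta=F^\delta+(S\xi)^\delta-S\xi^\delta$. By Friedrichs' commutator lemma, $F_\delta\to F$ in $H^1_{loc}(dt;\Hh^{-1})$. We pair $i\xi^\delta_t=S\xi^\delta+F_\delta$ with $\xi_t^\delta$ and get
\[
\frac d{dt}\Big(\tfrac12\la S\xi^\delta,\xi^\delta\ra+\la F_\delta,\xi^\delta\ra\Big)=\tfrac12\la S_t\xi^\delta,\xi^\delta\ra+\la\partial_tF_\delta,\xi^\delta\ra .
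\]
Letting $\delta\to0$ proves \eqref{energy}.

Suppose that $i\xi_1:=S(0)\xi(0)+F(0)\in\Hh^1$. For $t<0$ set $\xi=\xi(0)+t\xi_1$, $S=S(0)$ and $F=i\xi_1-S(0)\xi$. The extended $S$ and $F$ are Lipschitz, so the identity holds across $t=0$. The energy is continuous on $t\le0$, and hence the identity can be integrated from $0$.

{\bf Step 2. Positivity.} Let $\varphi\in C_c^\infty(\R^3\setminus\{0\})$ and $w=r\varphi$. Integration by parts gives
\[
\la H\varphi,Y\varphi\ra=\int_0^\infty\Big(m'\|w_r\|^2-\frac{m'''}4\|w\|^2+\frac m{r^3}\la Lw,w\ra_{\Sp}\Big)dr,
\]
with norms in $L^2(\Sp)$. We have $m'=\frac14(1+r)^{-5/4}$ and $m'''=\frac{45}{64}(1+r)^{-13/4}$. Hardy's inequality gives
\begin{gather*}
\int\frac{\|w\|^2dr}{(1+r)^{13/4}}\le\frac{64}{81}\int\frac{\|w_r\|^2dr}{(1+r)^{5/4}},\\
\int\frac{\|w\|^2dr}{r^2(1+r)^{5/4}}\le4\int\frac{\|w_r\|^2dr}{(1+r)^{5/4}} .
\end{gather*}
Since $\frac14-\frac14\cdot\frac{45}{81}=\frac19$ and $L\ge0$, we obtain
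\begin{align}\label{pos}
\la H\varphi,Y\varphi\ra\gtrsim\|\varphi\|_{LE}^2 .
\end{align}
The left side extends continuously to $\Hh^1$. We denote the extension by $\dot H(\varphi)$.

{\bf Step 3. The Morawetz identity.} We cannot test the equation with $Y\xi$, so we use difference quotients. Let $\theta_\sigma$ be the flow of $m\partial_r$, and put
\[
U_\sigma\varphi=e^{\sigma Y}\varphi=(\theta_\sigma')^{1/2}\,\frac{\theta_\sigma}r\,\varphi(\theta_\sigma,\omega).
\]
This group is unitary on $L^2$, commutes with $i$, and is strongly continuous on $\Hh^1$. With $S_\sigma=U_\sigma^*SU_\sigma$, the equation gives
\begin{align*}
\frac d{dt}\la i\xi,U_\sigma\xi\ra&=\la S\xi+F,U_\sigma\xi-U_{-\sigma}\xi\ra\\
&=\la(S-S_{-\sigma})\xi,U_\sigma\xi\ra+\la F,(U_\sigma-U_{-\sigma})\xi\ra .
\end{align*}
Change variables so that $\theta_\sigma$ acts on the coefficients. Then $\sigma^{-1}(S-S_{-\sigma})$ is a form in $(\varphi,\varphi_r,r^{-1}D\varphi)$ whose coefficients are uniformly bounded and converge locally in measure as $\sigma\to0$. The difference quotients of the linear coefficients converge in $L^2$. Also $\la i\xi,\xi\ra=0$. We may therefore integrate in $t$, divide by $2\sigma$ and let $\sigma\to0$. This yields
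\[
\tfrac12\la i\xi,Y\xi\ra\Big|_0^T=\int_0^T\big(\dot H(\xi)+\dot\Qq(\xi)\big)dt .
\]
Since $|\la i\xi,Y\xi\ra|\lesssim\|\xi\|_{\Hh^1}^2$, \eqref{Mor} follows from \eqref{pos}.
\end{proof}

\section{An elliptic estimate on the cylinder}

\begin{Lemma}\label{cyllemma}
Let $f:\R\to\mathcal A$ satisfy $\||f|_3\|_\ell<\infty$. There is a pair $(p,z)$, linear in $f$ and with values in $\mathcal K\times\mathcal K^\perp$, such that
\begin{gather*}
-p_s-p-z_{ss}-z_s+Lz=f,\\
\big\||p|_3+|p_s|_3+|z_{ss}|_3+|\Lambda z_s|_3+|\Lambda^2z|_3\big\|_\ell\lesssim\||f|_3\|_\ell .
\end{gather*}
If $v$ solves $-v_{ss}-v_s+Lv=f$, vanishes for $s\ge0$, and satisfies $e^{s/2}(v,v_s)\in L^2(\R;\mathcal A)$, then $\Pi v_s=p$ and $(1-\Pi)v=z$.
\end{Lemma}
\begin{proof}
The equation acts separately on each entry of a jet and commutes with $\Lambda$. So we may replace $\mathcal A$ by $L^2(\Sp)$. The function $p=-\int_{-\infty}^se^{s'-s}\Pi f\,ds'$ satisfies the required bound.

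On $\mathcal K^\perp$ the eigenvalues $\lambda$ of $L$ are bounded below by a positive number. Hence there is $\nu>0$ such that
\[
|\tau^2-i\tau+\lambda|\gtrsim1+|\tau|^2+\lambda\qquad\text{for }|\operatorname{Im}\tau|\le\nu .
\]
Suppose first that $f$ is supported in $[n,n+1]$, and define $z$ by the Fourier transform in $s$. We apply Plancherel's theorem on the lines $\operatorname{Im}\tau=\pm\nu$. It bounds the $L^2([l,l+1])$ norm of $(z_{ss},\Lambda z_s,\Lambda^2z)$ by $Ce^{-\nu|l-n|}\|f\|_{L^2}$. Summing in $l$ and $n$ proves the estimate.

For the last assertion, $\Pi v_s-p$ is a multiple of $e^{-s}$, so it vanishes by the condition at $-\infty$. On an eigenspace with $\lambda>0$, the difference $v-z$ is a combination of $e^{k_+s}$ and $e^{k_-s}$. Here $k_+>0$ and $k_-<-1$ are the roots of $k^2+k=\lambda$. Boundedness at $+\infty$ excludes the first, and the condition at $-\infty$ excludes the second.
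\end{proof}

\end{document}
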